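# The magnetization control problem: exterior coils and exact controllability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Landau–Lifshitz–Gilbert equation in a bounded sample, controlled by an electric current in an arbitrarily small region outside the sample. The applied field is then harmonic in the sample. We prove two results, both for large data and arbitrarily short times. First, two fixed coils suffice for approximate controllability within each homotopy class. Second, every trajectory in the homotopy class is reached exactly, by a current that is integrable in time. The current can be taken smooth if the target lies in a hemisphere. The main tool is a Runge approximation theorem with an estimate for the cost, which is applied to commutators of Möbius transformations.

## 1. Introduction

A basic problem in magnetic recording is to bring a ferromagnetic body into a prescribed state by means of an applied field. Let $\Omega\subset\mathbb R^3$ be a bounded $C^\infty$ domain. The magnetization $m:[0,T]\times\Omega\to S^2$ obeys the Landau–Lifshitz–Gilbert equation

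$$
\partial_t m=-\beta\, m\times H-\alpha\, m\times(m\times H),\qquad H=\Delta m+F(m)+h,\qquad \partial_\nu m|_{\partial\Omega}=0. \tag{1.1}
$$

Here $\alpha>0$ and $\beta\neq0$ are constants, $h$ is the applied field, and

$$
F(m)=\nabla\operatorname{div}E*(1_\Omega m)-(\nabla\Phi)(m),\qquad E(x)=\frac1{4\pi|x|}.
$$

The first term of $F$ is the stray field, and $\Phi\in C^\infty(\mathbb R^3)$ is the anisotropy energy density. Local regular solutions are constructed in [CF].

Control results are known in several special geometries. Domain walls and steady states in nanowires were studied in [CLT, PT]. Switching of small ellipsoidal samples was studied in [AB], and networks of such samples in [ACLP]. For the related harmonic map heat flow, [Li] steers data with values in a hemisphere to constants, and [CX] gives global controllability results on the circle. The last two works use controls that are prescribed freely on an open part of the domain.

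A magnetic field cannot be prescribed in this way. It is produced by currents outside the sample, so it is curl free and divergence free inside. To our knowledge it has been open whether (1.1) is controllable in a general domain by such fields, even approximately. This is the question we address.

Let $W$ be any nonempty open subset of the unbounded component of $\mathbb R^3\setminus\overline\Omega$, and set

$$
\mathcal J(W)=\{j\in C_c^\infty(W;\mathbb R^3)\,;\ \operatorname{div}j=0\}.
$$

The control is a current $j(t)\in\mathcal J(W)$, and the applied field is given by the Biot–Savart law

$$
h(t)=\operatorname{curl}E*j(t). \tag{1.2}
$$

**Definition.** Let $h\in L^1(0,T;L^\infty(\Omega))$. A *solution* of (1.1) is a map $m\in C([0,T];W^{1,6}(\Omega;S^2))$ that satisfies

$$
\partial_tm=\operatorname{div}(\alpha\nabla m-\beta m\times\nabla m)+\alpha|\nabla m|^2m+(\alpha-\beta m\times)(F(m)+h)^\top \tag{1.3}
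$$

weakly, with the natural boundary condition. Here $b^\top=b-(b\cdot m)m$. A *trajectory* is a solution with $h=0$.

Solutions are unique (Lemma 2.1). Since $H^2(\Omega)\subset W^{1,6}(\Omega)\subset C(\overline\Omega)$, this class contains the usual regular solutions, and the homotopy class of $m(t):\overline\Omega\to S^2$ is conserved. Our first result shows that homotopy is the only obstruction to approximate controllability, even with two scalar controls.

**Theorem 1.1.** *There are $j_1,j_2\in\mathcal J(W)$, depending only on $\Omega$ and $W$, with the following property. Let $T,\varepsilon>0$, and let $m_0,m_1\in W^{1,6}(\Omega;S^2)$ be homotopic. Then there are $a_1,a_2\in C_c^\infty(0,T)$ such that the solution of (1.1)–(1.2) with $j=a_1(t)j_1+a_2(t)j_2$ and $m(0)=m_0$ exists on $[0,T]$ and satisfies*

$$
\|m(T)-m_1\|_{W^{1,6}(\Omega)}<\varepsilon .
$$

Because of parabolic smoothing, the natural targets for exact control are trajectories. The next theorem is our main result.

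**Theorem 1.2.** *Let $T>0$, let $\bar m$ be a trajectory on $[0,T]$, and let $m_0\in W^{1,6}(\Omega;S^2)$ be homotopic to $\bar m(0)$. There is a current $j(t)\in\mathcal J(W)$, smooth in $(t,x)$ except at one instant, with*

$$
\int_0^T\|j(t)\|_{C^\ell}\,dt<\infty\qquad\text{for every }\ell\geq0,
$$

*such that the solution of (1.1)–(1.2) with $m(0)=m_0$ exists on $[0,T]$ and satisfies $m(T)=\bar m(T)$.*

**Remark.** In particular, every stationary state homotopic to $m_0$, stable or not, is reached exactly. This holds even if the uncontrolled solution starting from $m_0$ blows up before time $T$.

The result relies on the nonlinearity. For example, let $\Omega$ be a ball, omit $F$, and linearize at a constant state. The control becomes a harmonic source term. By the mean value property it has no effect on any nonconstant radial Neumann eigenfunction.

For targets close to a single-domain state we obtain more regular controls.

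**Theorem 1.3.** *In Theorem 1.2, assume also that $\bar m(t_1)\cdot e>0$ on $\overline\Omega$ for some $t_1\in[0,T]$ and some unit vector $e$. Then one can take $j\in C_c^\infty((0,T)\times W)$.*

**Remark.** The hemisphere condition concerns only the target. We do not know whether the current can be taken bounded for general targets. The undamped case $\alpha=0$ is not covered.

The proofs have three components. The first is that a strong short pulse acts on $m(x)$ by a Möbius transformation depending on $x$. We exploit this by lifting (1.1) to a semilinear equation for matrices. The underlying complex structure of (1.1) appears in [LN]. Theorem 1.1 then follows from a Lie bracket argument of the kind used for ensembles of noninteracting spins [LK, BCR, ABS] and in the small-time control of PDE [AS, BP].

The second component is quantitative. Harmonic fields of frequency at most $N$ can be approximated by coil fields at cost $e^{CN}$. We derive this from propagation of smallness by duality, following [Ro, RS1, RS2]. By Calderón's observation [Ca], every plane wave is a product of two harmonic exponentials. It follows that all perturbations of frequency at most $N$ are generated by commutators whose *length is independent of $N$*.

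The third component is an alternation of pulses and free evolution, as in [LR]. An error of size $2^{-n}$ can be corrected cheaply up to any frequency $N\ll n$. Dissipation reduces the higher frequencies in a time slightly longer than $N^{-2}$, and these times can be made summable in $n$.

Section 2 contains the functional setting and the lift. Section 3 proves the Runge approximation result, and Section 4 applies it to commutators. Section 5 estimates the effect of short pulses. Theorem 1.1 is proved in Section 6, and Theorems 1.2 and 1.3 in Section 7.

## 2. Preliminaries

### 2.1. Function spaces

Let $c=\alpha-i\beta$ and

$$
X=W^{1,6}(\Omega;\mathbb C^{2\times2}),\qquad X_1=H^{9/8,6}(\Omega;\mathbb C^{2\times2}).
$$

Both spaces are Banach algebras, and $C^2(\overline\Omega)\subset X_1\subset X\subset C(\overline\Omega)$. We write $\mathcal G$ for the group of invertible elements of $X$ and $\mathcal G_0$ for its identity component. The notation $O_X(r)$ means a term whose $X$ norm is at most $Cr$.

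Let $S(t)=e^{tc\Delta}$, where $\Delta$ carries the Neumann condition. Since $\operatorname{Re}c>0$, this is an analytic semigroup with maximal regularity on $L^p$, $1<p<\infty$ [DHP]. The domain of $(1-\Delta)^{s/2}$ is $H^{s,p}(\Omega)$ when $0\le s<1+1/p$ [Se]. Thus no boundary condition appears in $X$ or $X_1$, and $S$ is strongly continuous on $X$. Using also Sobolev embedding, we have for $0<t\le1$

$$
\begin{gathered}
\|S(t)\|_{X\to X}\le C,\qquad \|S(t)\|_{L^6\to X}\le Ct^{-1/2},\qquad \|S(t)\|_{L^3\to X}\le Ct^{-3/4},\\
\|S(t)\|_{X\to X_1}\le Ct^{-1/16},\qquad \|S(t)-1\|_{X_1\to X}\le Ct^{1/16},\qquad \|S(t)-1\|_{X\to L^6}\le Ct^{1/2}.
\end{gathered}\tag{2.1}
$$

Fix an open cube $Q\supset\overline\Omega$. Let $\Pi_N$ be a smooth even Fourier cutoff to frequencies $|k|\le N$ on $Q$-periodic functions, equal to one for $|k|\le N/2$. We apply it to functions on $\Omega$ after a fixed bounded extension. Then

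$$
\|\Pi_Nv\|_{W^{1,6}}\le C\|v\|_{W^{1,6}},\qquad \|v-\Pi_Nv\|_{L^6}\le CN^{-1}\|v\|_{W^{1,6}}. \tag{2.2}
$$

### 2.2. Weak solutions

**Lemma 2.1.** *Two solutions with the same field and initial value coincide.*

*Proof.* Let $u=m-m'$, and test the difference of the equations (1.3) with $u$. We have $(m\times\nabla u)\cdot\nabla u=0$. The gradients of $m$ and $m'$ are bounded in $L^6$, and $F$ is Lipschitz in $L^2$ on $S^2$-valued maps. Hence

$$
\tfrac12\tfrac d{dt}\|u\|_{L^2}^2+\alpha\|\nabla u\|_{L^2}^2\le C\|u\|_{L^3}\|\nabla u\|_{L^2}+C\|u\|_{L^3}^2+C(1+\|h\|_{L^\infty})\|u\|_{L^2}^2 .
$$

Now use $\|u\|_{L^3}^2\le C\|u\|_{L^2}\|u\|_{H^1}$, Young's inequality and Gronwall's lemma. ∎

### 2.3. A semilinear lift

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and put $\sigma(b)=\frac12\sum b_l\sigma_l$ for $b\in\mathbb C^3$. With complex bilinear dot and cross products,

$$
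[\sigma(a),\sigma(b)]=i\sigma(a\times b),\qquad [\sigma(a),[\sigma(b),\sigma(v)]]=\sigma\big((a\cdot b)v-(a\cdot v)b\big). \tag{2.3}
$$

Identify the complex line spanned by $\psi\in\mathbb C^2$ with the point $m\in S^2$ given by $m_l=\psi^*\sigma_l\psi/|\psi|^2$. Then $GL(2,\mathbb C)$ acts on $S^2$. For a matrix $\xi$, set $\xi^\#(m)=\frac d{ds}\big|_{s=0}e^{s\xi}\cdot m$. Direct differentiation gives

$$
\sigma(b)^\#(m)=b^\top\quad(b\in\mathbb R^3),\qquad (i\xi)^\#(m)=m\times\xi^\#(m). \tag{2.4}
$$

Moreover, $\xi^\#(m)=0$ exactly when $\xi$ preserves the line $m$.

Fix a smooth map $m_*:\overline\Omega\to S^2$ that is homotopic to $m_0$ and constant along the normals near $\partial\Omega$.

**Lemma 2.2.** *If $m\in W^{1,6}(\Omega;S^2)$ is homotopic to $m_*$, then $m=g\cdot m_*$ for some $g\in\mathcal G_0$.*

*Proof.* Let $P_p=\frac12+\sigma(p)$ be the orthogonal projection onto the line $p\in S^2$. The matrix

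$$
K(p',p)=P_{p'}P_p+(1-P_{p'})(1-P_p)
$$

has determinant $(1+p\cdot p')/2$ and maps the line $p$ into the line $p'$. Also $K(p,p)=1$.

By approximating a homotopy, choose maps $m_*=p_0,p_1,\dots,p_r=m$ in $W^{1,6}(\Omega;S^2)$ with $|p_{l+1}-p_l|<1$. Normalized linear interpolation joins $K(p_{l+1},p_l)$ to $1$ in $\mathcal G$. The ordered product of these matrices is the required $g$. ∎

If $m=g\cdot m_*$, the chain rule gives

$$
(\Delta m)^\top=((\Delta g)g^{-1})^\#(m)+\mathcal R(x,g,\nabla g).
$$

Here $\mathcal R$ is tangent to $S^2$ at $m$. It is a polynomial of degree at most two in the real and imaginary parts of $\nabla g$, with coefficients smooth in $(x,g)$. Therefore

$$
\mathcal N(g)=c\,\sigma\big(\mathcal R(x,g,\nabla g)+F(g\cdot m_*)\big)g
$$

defines a $C^\infty$ map $\mathcal G\to L^3$. Consider the equation

$$
\partial_tg=c\Delta g+\mathcal N(g)+Ug,\qquad \partial_\nu g=0,\qquad U=c\sigma(h)+\lambda, \tag{2.5}
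$$

where $h$ and the complex scalar function $\lambda$ are smooth. By (2.1) and the contraction principle, it has a unique local mild solution $g\in C([0,t_*];\mathcal G)$. This solution depends continuously on the initial value [He, Chapter 3].

By maximal regularity, $g$ is a strong solution with values in $W^{2,3}$ for almost every positive time. Since $\partial_tm=((\partial_tg)g^{-1})^\#(m)$, (2.4) shows that **$m=g\cdot m_*$ solves (1.1)**. The function $\lambda$ has no effect on $m$, so we may use it as an additional control.

Let $\Psi(t,g)$ be the local semiflow of (2.5) with $U=0$. For $g$ in a compact subset of $\mathcal G$ and small $t>0$,

$$
\|\partial_t^lD_g^r\Psi(t,g)\|\le C_{l,r}\,t^{-l}. \tag{2.6}
$$

To see this, note that $\gamma(t)=\Psi(\rho t,g)$ is the fixed point of

$$
\gamma(t)=S(\rho t)g+\rho\int_0^tS(\rho(t-s))\mathcal N(\gamma(s))\,ds .
$$

By analyticity, the $\rho$-derivatives of $S(\rho t)$ near $\rho=1$ satisfy the same bounds as $S(t)$. The implicit function theorem shows that $\gamma$ is smooth in $(\rho,g)$. Differentiating at $\rho=1$ gives (2.6).

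Uncontrolled solutions are therefore smooth in $t>0$ with values in $X$. The stray field operator is bounded on each $W^{l,p}(\Omega)$, $1<p<\infty$, by regularity for the transmission problem (cf. [CF]). Applying elliptic regularity to (2.5) and its time derivatives shows that these solutions are also smooth on $\overline\Omega$, locally uniformly in $t>0$.

## 3. Propagation of smallness and the cost of approximation

Choose a ball $B$ whose closed double $\overline{2B}$ lies in $W$. Let $\chi_0$ be a radial mollifier whose radius is less than that of $B$. For $f\in\mathcal F:=L^2(B;\mathbb R^3)$ set

$$
j_f=\operatorname{curl}(\chi_0*f)\in\mathcal J(W).
$$

By (1.2) and the mean value property, the field of this current is

$$
h_f=\nabla\operatorname{div}E*f\qquad\text{outside }\overline{2B}.
$$

For every $\ell$ we have $\|j_f\|_{C^\ell}+\|h_f\|_{C^\ell(\overline\Omega)}\le C_\ell\|f\|_{\mathcal F}$. All our currents will be of this form.

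Fix $R$ with $\overline\Omega\cup\overline{2B}\subset B_{R-2}$. The next result is a version for coil fields of the polynomial Runge estimate in [RS2]. For the duality between quantitative unique continuation and the cost of approximation, see also [Ro] and [RS1, Section 3].

**Proposition 3.1.** *There are $C,\mu>0$ with the following property. For any real harmonic function $q$ in $\mathbb R^3$, any unit vector $e$ and any $0<\delta<1$, there is $f\in\mathcal F$ with*

$$
\|h_f-\nabla\partial_eq\|_{C^2(\overline\Omega)}\le\delta\|q\|_{L^\infty(B_R)},\qquad \|f\|_{\mathcal F}\le C\delta^{-\mu}\|q\|_{L^\infty(B_R)}.
$$

*Proof.* We may assume $\|q\|_{L^\infty(B_R)}=1$.

*Step 1: Propagation of smallness.* Let $\Sigma=\{R-2\le|x|\le R-1\}$. Choose a bounded connected open set $\mathcal O\supset\overline{2B}\cup\Sigma$ whose closure misses $\overline\Omega$. Then choose an open set $D$ with $\overline\Omega\subset D\subset B_{R-2}\setminus\overline{\mathcal O}$. Define $A:L^2(B)\to L^2(D)$ by $A\varphi=(E*\varphi)|_D$.

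For $v\in L^2(D)$, the function $w=E*v$ is harmonic in $\mathcal O$. It satisfies $w|_B=A^*v$ and $\|w\|_{L^2(\mathcal O)}\le C\|v\|$. The three balls inequality, iterated along finitely many chains of balls [ARRV], gives $\gamma\in(0,1)$ such that

$$
\|w\|_{L^2(\Sigma)}\le C\|A^*v\|^\gamma\|v\|^{1-\gamma}.
$$

*Step 2: Duality.* Let $\chi\in C_c^\infty(B_{R-1})$ equal one on $B_{R-2}$. Then $\chi q=E*\varphi_0$, where $\varphi_0=-\Delta(\chi q)$ is supported in $\Sigma$ and $\|\varphi_0\|_{L^2}\le C$. With $\mu=(1-\gamma)/\gamma$, Young's inequality gives

$$
|(q,v)_{L^2(D)}|=|(\varphi_0,w)|\le C\big(\delta\|v\|+\delta^{-\mu}\|A^*v\|\big).
$$

Apply the Hahn–Banach theorem to the functional $(\delta v,\delta^{-\mu}A^*v)\mapsto(q,v)$ on a subspace of $L^2(D)\oplus L^2(B)$. We obtain $\varphi\in L^2(B)$ with

$$
\|q-A\varphi\|_{L^2(D)}\le C\delta,\qquad \|\varphi\|_{L^2(B)}\le C\delta^{-\mu}.
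$$

The error is harmonic in $D$, so its $C^4(\overline\Omega)$ norm is at most $C\delta$. Take $f=\varphi e$ and rescale $\delta$. ∎

The operator $\partial_e$ maps the harmonic polynomials onto themselves. The proposition therefore applies to the gradient of any harmonic polynomial, and in particular to constant fields.

For a frequency $k\neq0$ of the cube $Q$, choose a real vector $k'\perp k$ with $|k'|=|k|$, and set $\zeta_\pm=\frac12(ik\pm k')$. Then

$$
\zeta_\pm\cdot\zeta_\pm=0,\qquad \zeta_++\zeta_-=ik,\qquad \zeta_+\times\zeta_-=-\tfrac i2\,k\times k'. \tag{3.1}
$$

An *elementary field of order $N$* is a constant field of length at most one, or a field

$$
\operatorname{Re}(z\,\zeta_\pm e^{\zeta_\pm\cdot x}),\qquad z\in\mathbb C,\quad |z|\le1,\quad 0<|k|\le N .
$$

The latter equals $\nabla\partial_eq$ with $e=k/|k|$ and $q=\operatorname{Re}\big(ze^{\zeta_\pm\cdot x}/(\zeta_\pm\cdot e)\big)$. Proposition 3.1 thus gives the following statement. For every $K>0$, every $N\ge1$ and every elementary field $h$ of order $N$, there is $f\in\mathcal F$ with

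$$
\|h_f-h\|_{C^2(\overline\Omega)}\le e^{-KN},\qquad\|f\|_{\mathcal F}\le e^{C_KN}. \tag{3.2}
$$

## 4. Commutators of coil fields

We call $U=c\sigma(h_f)+\lambda$ an *admissible control* if $f$ and $\lambda$ are smooth and compactly supported in time, with values in $\mathcal F$ and $C^\infty(\overline\Omega;\mathbb C)$ respectively. Its *cost* is

$$
\int\big(\|f(t)\|_{\mathcal F}+\|\lambda(t)\|_{C^2}\big)\,dt .
$$

Up to a constant, the cost bounds $\int\|U\|_{X_1}\,dt$. The *propagator* of $U$ is the solution of $G'=UG$ that equals $1$ before the support of $U$.

**Proposition 4.1.** *There are $C,C_1>0$ with the following property. Let $N\ge1$, $0<\varepsilon\le e^{-C_1N}$ and $\tau>0$, and let $\|v\|_X\le\varepsilon$. Then there is an admissible control supported in $(0,\tau)$, of cost at most $\varepsilon^{1/20}$, whose propagator satisfies*

$$
\|G(\tau)-1\|_X\le C\varepsilon,\qquad \|G(\tau)-1-v\|_{L^6}\le C\varepsilon/N .
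$$

*Proof.* *Step 1: Brackets of bounded length.* In this step, a bracket means an iterated commutator of matrices $c\sigma(h)$, with each $h$ elementary of order $N$. A combination means a real linear combination in which the number of terms and the coefficients are bounded independently of $N$.

Since $\alpha\ne0$, the numbers $c$ and $ic^2$ are linearly independent over $\mathbb R$. By the first identity in (2.3), each constant traceless matrix of bounded size is a combination of brackets of length at most two.

The maps $M_{a,b}:v\mapsto(a\cdot b)v-(a\cdot v)b$, with $a,b\in\mathbb C^3$, span all complex linear maps of $\mathbb C^3$. Indeed, $\sum_lM_{e_l,e_l}$ is twice the identity, and rank one maps are then obtained by subtraction. By the second identity in (2.3), $\sigma(cMh)$ is a combination of brackets of length at most five whenever $h$ is elementary and $M$ is a complex matrix of bounded size.

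Apply this to the real and imaginary parts of $\zeta_\pm e^{\zeta_\pm\cdot x}$. Since $|\zeta_\pm|$ is bounded below, $e^{\zeta_\pm\cdot x}\xi$ is such a combination for every constant traceless $\xi$ of bounded size.

Every traceless matrix is a sum of three commutators of traceless matrices, and

$$
e^{ik\cdot x}[\xi,\xi']=[e^{\zeta_+\cdot x}\xi,\ e^{\zeta_-\cdot x}\xi'].
$$

The function $\Pi_Nv/\varepsilon$ has $O(N^3)$ Fourier coefficients, all bounded. Its traceless part is therefore a sum of $O(N^3)$ brackets of length at most ten, with bounded real coefficients. We absorb each coefficient into one entry of its bracket.

*Step 2: Replacement by coil fields.* Approximate all entries by (3.2), with $K$ fixed and large. By multilinearity, the total error is at most $1/N$ in $X$. We count the scalar part of $\Pi_Nv/\varepsilon$ as one more bracket, of length one.

By (2.2) we obtain $P=\sum_{r=1}^JP_r$, with $J\le CN^3$, such that

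$$
\|P\|_X\le C,\qquad\|\varepsilon P-v\|_{L^6}\le C\varepsilon/N .
$$

Each $P_r$ is a bracket of length $l_r\le10$. Its entries have the form $c\sigma(h_f)+\lambda$ with $\|f\|_{\mathcal F}+\|\lambda\|_{C^2}\le\Lambda:=e^{CN}$.

*Step 3: Group commutators.* We use the identity

$$
aba^{-1}b^{-1}-1=[a-1,b-1]\,a^{-1}b^{-1}.
$$

By induction on the length, there is a word of bounded length in the exponentials $e^{\pm s\xi}$ of the entries $\xi$ of $P_r$ that equals

$$
1+s^{l_r}P_r+O_X\big((s\Lambda)^{l_r+1}\big),\qquad s\Lambda\le1 .
$$

Take $s=\varepsilon^{1/l_r}\le\varepsilon^{1/10}$ and multiply the $J$ words. If $C_1$ is large, the product is $1+\varepsilon P+O_X(e^{CN}\varepsilon^{11/10})$.

Each factor $e^{\pm s\xi}$ is the propagator of $\pm s\,\varphi(t)\xi$, where $\varphi\ge0$ is a bump function with integral one. Place these bumps in consecutive subintervals of $(0,\tau)$. The total cost is at most $e^{CN}\varepsilon^{1/10}$. Increasing $C_1$ gives the result. ∎

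Brackets of length two only produce divergence free fields. For Theorem 1.3 we use the fact that a multiple of $m$ can be added to a field without changing its effect.

**Lemma 4.2.** *Let $p\in C^\infty(\overline\Omega;S^2)$ satisfy $p\cdot e>0$. Let $b$ be a real vector field with $b\cdot p=0$ and $\|b\|_{W^{1,6}}\le\varepsilon$. For $N_1\ge2$ and $N=N_1^{9/8}$ there is a field $V=\sum_{r=1}^Jh_{f_r}\times h_{\tilde f_r}$ with*

$$
J\le CN^3,\qquad \|f_r\|_{\mathcal F}+\|\tilde f_r\|_{\mathcal F}\le e^{CN}\sqrt\varepsilon,\qquad\|V\|_{C^2(\overline\Omega)}\le N^C\varepsilon,
$$

*whose part $V^\top$ orthogonal to $p$ satisfies*

$$
\|V^\top-b\|_{W^{1,6}}\le C\varepsilon,\qquad\|V^\top-b\|_{L^6}\le C\varepsilon/N_1 .
$$

*The constants depend on $p$ only through $\min p\cdot e$ and finitely many derivatives of $p$.*

*Proof.* By scaling we may take $\varepsilon=1$. Let $b_1=\Pi_{N_1}b$, so that $\|b_1\|_{C^l}\le C_lN_1^l$. Extend $p/(p\cdot e)$ to a smooth field $z$ on $\mathbb R^3$ with $z\cdot e=1$ everywhere and $z=e$ outside a compact set. Solve

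$$
\operatorname{div}(\vartheta z)=-\operatorname{div}b_1,\qquad \vartheta|_{\{x\cdot e=0\}}=0
$$

along the characteristics. The Poincaré homotopy formula gives $b_1+\vartheta z=\operatorname{curl}A$, with $\|A\|_{C^l(Q)}\le C_lN_1^{l+1}$.

Take $\chi\in C_c^\infty(Q)$ equal to one near $\overline\Omega$, and set $V_0=\operatorname{curl}\Pi_N(\chi A)$. For a fixed large $l$,

$$
\|V_0-b_1-\vartheta z\|_{C^1(\overline\Omega)}\le C_lN^{2-l}N_1^{l+1}\le C/N_1 .
$$

Since $z$ is parallel to $p$ on $\overline\Omega$, (2.2) shows that $V_0$ satisfies the estimates required of $V$.

The field $V_0$ has mean zero, and its $k$th Fourier coefficient is orthogonal to $k$. This coefficient is a complex combination of the vectors $k\times k'$ for two orthogonal choices of $k'$. By (3.1), $V_0$ is a sum of $O(N^3)$ cross products of elementary fields, with real coefficients at most $N^C$. Replace these fields by coil fields, using (3.2) with $K$ large. ∎

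## 5. Short pulses

We first consider a pulse of fixed strength.

**Lemma 5.1.** *Let $\xi=c\sigma(h_f)+\lambda$ be independent of time, and let $\varphi\in C_c^\infty(0,1)$ have integral one. For $g_0\in\mathcal G$ and small $\tau$, the solution of (2.5) with $U=\tau^{-1}\varphi(t/\tau)\xi$ and $g(0)=g_0$ exists on $[0,\tau]$. Moreover $g(\tau)\to e^\xi g_0$ in $X$ as $\tau\to0$.*

*Proof.* Let $z(s)=\exp(\xi\int_0^s\varphi)\,g_0$ and $y(s)=g(\tau s)-z(s)$. The curve $z([0,1])$ is compact, and $\mathcal N$ is bounded and Lipschitz in a neighbourhood of it. As long as $y$ is small,

$$
\begin{aligned}
y(s)={}&(S(\tau s)-1)g_0+\int_0^s\big(S(\tau(s-r))-1\big)\varphi\,\xi z\,dr\\
&+\int_0^sS(\tau(s-r))\varphi\,\xi y\,dr+O_X(\tau^{1/4}).
\end{aligned}
$$

The first two terms tend to zero uniformly, by strong continuity. Gronwall's lemma and a continuation argument finish the proof. ∎

Next we consider weak pulses near an uncontrolled solution $\bar g$. Let $I$ be a compact time interval lying strictly after the initial time of $\bar g$. Thus $\bar g$ is smooth on $I\times\overline\Omega$.

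Let $t'=t+\tau+\theta$, and suppose $[t,t']\subset I$. Let $U$ be admissible and supported in $(t,t+\tau)$, and let $g$ solve (2.5) starting at time $t$. Put $u=g-\bar g$, and assume

$$
\int\|U\|_{X_1}\,ds\le a,\qquad\|u(t)\|_X\le a .
$$

We take $a,\tau,\theta$ sufficiently small, depending only on $\bar g$ and $I$. All constants below are uniform in $t$.

**Lemma 5.2.** *The solution exists on $[t,t']$, and $\|u\|_X\le Ca$ there. If $G$ is the propagator of $U$, then*

$$
u(t+\tau)=S(\tau)u(t)+(G(t+\tau)-1)\bar g(t)+O_X\big(a\|u(t)\|_X+a\tau^{1/16}\big), \tag{5.1}
$$

$$
\|u(t')\|_X\le C\theta^{-1/2}\|u(t+\tau)\|_{L^6}+C\theta^{1/4}\|u(t+\tau)\|_X . \tag{5.2}
$$

*Proof.* Duhamel's formula reads

$$
u(s)=S(s-t)u(t)+\int_t^sS(s-r)\big[\mathcal N(\bar g+u)-\mathcal N(\bar g)+U(\bar g+u)\big]\,dr .
$$

As long as $u$ is small, (2.1) gives

$$
\sup\|u\|_X\le Ca+C\big((\tau+\theta)^{1/4}+a\big)\sup\|u\|_X .
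$$

This proves the first assertion. On $[t+\tau,t']$ we have $U=0$, and the same argument gives $\sup\|u\|_X\le C\|u(t+\tau)\|_X$. Estimating the linear term from $L^6$ to $X$ then gives (5.2).

For (5.1), let $z(s)=(G(s)-1)\bar g(t)$. Then $z'=U(\bar g(t)+z)$ has norm at most $Ca$ in $L^1(X_1)$. By (2.1), for $s\le t+\tau$,

$$
\int_t^sS(s-r)z'(r)\,dr=z(s)+O_X(a\tau^{1/16}).
$$

Also $\bar g(r)-\bar g(t)=O_X(\tau)$. Hence $y=u-z$ satisfies

$$
y(s)=S(s-t)u(t)+\int_t^sS(s-r)Uy\,dr+O_X(a\tau^{1/16}).
$$

This gives $\sup\|y\|_X\le C(\|u(t)\|_X+a\tau^{1/16})$, and (5.1) follows. ∎

The error $a\tau^{1/16}$ in (5.1) is linear in the control. To obtain smooth controls we remove it by imposing vanishing moments. The use of second order terms after cancelling the first order response is familiar from [CC].

**Lemma 5.3.** *Let $L\ge1$. Assume in addition that $\|u(t)\|_X\le a^2$ and that $\int s^lU(s)\,ds=0$ for $0\le l<L$. Put*

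$$
Z(s)=\int_t^sU(r)\,dr,\qquad y_0=S(\tau)u(t)+\Big(\int UZ\,ds\Big)\bar g(t).
$$

*Then*

$$
\|u(t')\|_X\le C\theta^{-1/2}\|y_0\|_{L^6}+C\theta^{1/4}\|y_0\|_X+C(a^2\tau^{1/16}+a^3)+C_La(\tau/\theta)^L .
$$

*Proof.* *Step 1: The linear response.* Let $u_1$ be the mild solution of

$$
\partial_su_1=c\Delta u_1+\mathcal N'(\bar g)u_1+U\bar g,\qquad u_1(t)=0 .
$$

As in Lemma 5.2, $u_1(s)=Z(s)\bar g(t)+O_X(a\tau^{1/16})$ during the pulse. Since $Z(t+\tau)=0$, we have $u_1=O_X(a\tau^{1/16})$ afterwards.

At the final time,

$$
u_1(t')=\int K(s)U(s)\,ds,\qquad K(s)\xi=D_g\Psi(t'-s,\bar g(s))[\xi\bar g(s)].
$$

By (2.6), $\|K^{(L)}(s)\|_{X\to X}\le C_L\theta^{-L}$ on $[t,t+\tau]$. Taylor's formula and the moment conditions give $\|u_1(t')\|_X\le C_La(\tau/\theta)^L$.

*Step 2: The remainder.* The function $y=u-u_1$ solves

$$
\partial_sy=c\Delta y+\mathcal N'(\bar g)y+Uu_1+Uy+w,\qquad\|w\|_{L^3}\le C\|u\|_X^2 .
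$$

Duhamel's formula first gives $\|y\|_X\le Ca^2$ on $[t,t']$. Next insert the expansion of $u_1$ during the pulse. Since $UZ\bar g(t)$ has norm at most $Ca^2$ in $L^1(X_1)$, we obtain

$$
y(t+\tau)=y_0+O_X(a^2\tau^{1/16}+a^3).
$$

After the pulse, $\|w\|_{L^3}\le C(a^2\tau^{1/8}+a^4)$. The argument for (5.2), with this additional source, bounds $y(t')$ by the first three terms in the statement. ∎

## 6. Proof of Theorem 1.1

*Step 1: The two coils.* We choose coil fields $h_1=h_{f_1}$ and $h_2=h_{f_2}$ such that $h_1\times h_2\neq0$ on $\overline\Omega$, and such that

$$
\Gamma=(|h_1|^2,\ |h_2|^2,\ h_1\cdot h_2):\overline\Omega\to\mathbb R^3
$$

is an embedding. To do so, consider the gradients of the harmonic polynomials

$$
x_1+\tfrac\delta2(x_1^2-x_3^2)+\delta x_2x_3,\qquad x_2+\tfrac\delta2(x_2^2-x_3^2).
$$

For these fields $\Gamma=(1,1,0)+\delta(2x_1,2x_2,x_3)+O(\delta^2)$ in $C^1(B_R)$. Both conditions therefore hold for small $\delta$. They are open in $C^1(\overline\Omega)$, so Proposition 3.1 provides $f_1$ and $f_2$.

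Put $j_l=j_{f_l}$ and $\xi_l=c\sigma(h_l)$. In this section we only use admissible controls of the form $a_1(t)\xi_1+a_2(t)\xi_2+\lambda$.

*Step 2: A Lie algebra.* Let $\mathcal S$ be the set of $G\in\mathcal G$ such that every $g_0\in\mathcal G$ can be steered into any neighbourhood of $Gg_0$ in arbitrarily short time. This set is closed in $\mathcal G$.

It is also closed under products. To realize $G_2G_1$, first choose a control for $G_2$ starting at $G_1g_0$. By continuous dependence it works on a neighbourhood of $G_1g_0$, and we can steer $g_0$ into that neighbourhood.

The product and commutator formulas for exponentials in a Banach algebra now show that

$$
\mathfrak g=\{\xi\in X\,;\ e^{s\xi}\in\mathcal S\text{ for all }s\in\mathbb R\}
$$

is a closed real Lie algebra. By Lemma 5.1 it contains $\xi_1$, $\xi_2$ and all scalar elements of $X$.

*Step 3: $\mathfrak g=X$.* Put $w=h_1\times h_2$ and $\eta=[\xi_1,\xi_2]=ic^2\sigma(w)$. Define

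$$
\mathcal A=\{\phi\in W^{1,6}(\Omega;\mathbb C)\,;\ \phi\eta\in\mathfrak g\}.
$$

This is a closed real subspace containing $1$. By (2.3),

$$
[\xi_l,[\xi_r,\phi\eta]]=c^2(h_l\cdot h_r)\,\phi\eta .
$$

Thus $\mathcal A$ is invariant under multiplication by $c^2h_l\cdot h_r$.

Since $\alpha\beta\ne0$, the function $c^2|h_1|^2$ takes its values in a compact segment disjoint from $\mathbb R$. By Runge's theorem in one complex variable, there are polynomials converging to $i$ near this segment and to $-i$ near its conjugate. After symmetrization they have real coefficients. Their compositions with $c^2|h_1|^2$ converge to $i$ in $C^1(\overline\Omega)$. Hence $\mathcal A$ is invariant under multiplication by $i$.

It follows that $\mathcal A$ contains all complex polynomials in $\Gamma$. Since $\Gamma$ is an embedding, these are dense, and $\mathcal A=W^{1,6}(\Omega;\mathbb C)$. Taking one more bracket, we see that $\mathfrak g$ contains

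$$
\phi\,\sigma(w),\qquad\phi\,\sigma(h_1\times w),\qquad\phi\,\sigma(h_2\times w)
$$

for every $\phi$. The three vectors form a smooth frame, so $\mathfrak g=X$. Every element of $\mathcal G_0$ is a finite product of exponentials, and therefore $\mathcal G_0\subset\mathcal S$.

*Step 4: Prescribing the time.* We prove the following statement.

$(*)$ *For any $g_0,g_1\in\mathcal G_0$, any neighbourhood $\mathcal V$ of $g_1$ and any $T>0$, there is an admissible control supported in $(0,T)$ that steers $g_0$ to a point $g(T)\in\mathcal V$.*

Choose a neighbourhood $\mathcal V'$ of $g_1$ and a time $t_*>0$ such that uncontrolled solutions starting in $\mathcal V'$ remain in $\mathcal V$ for time $t_*$. Steer $g_0$ into $\mathcal V'$ in time less than $T$.

If more than $t_*$ remains, wait for time $t_*$ and then steer back into $\mathcal V'$, using less than the remaining time. After finitely many repetitions at most $t_*$ remains, and we wait until time $T$. This proves $(*)$.

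The map $g\mapsto g\cdot m_*$ is continuous into $W^{1,6}$. Theorem 1.1 now follows from $(*)$ and Lemma 2.2. ∎

## 7. Proofs of Theorems 1.2 and 1.3

For Theorem 1.2 set $t_1=0$. For Theorem 1.3 we may assume $t_1<T$, by continuity. Lift $\bar m(t_1)$ to $\mathcal G_0$ by Lemma 2.2, and let $\bar g$ be the uncontrolled solution of (2.5) with this value at time $t_1$. By Lemma 2.1, $\bar m=\bar g\cdot m_*$ as long as both are defined.

Fix a nondegenerate interval $I=[T_0,T_*]\subset(t_1,T)$ on which $\bar g$ exists. In the case of Theorem 1.3, we also require $\bar m\cdot e>0$ on $I\times\overline\Omega$. Set

$$
\varepsilon_n=2^{-n},\qquad\theta_n=n^{-3/2}.
$$

Let $n_0$ be large, with $2\sum_{n\ge n_0}\theta_n<T_*-T_0$. By $(*)$, we can steer a lift of $m_0$ so that $\|g(T_0)-\bar g(T_0)\|_X\le\varepsilon_{n_0}$.

In both proofs we construct times $s_{n_0}=T_0$ and $s_{n+1}=s_n+\tau_n+\theta_n$, with $0<\tau_n\le\theta_n$. We also construct controls supported in $(s_n,s_n+\tau_n)$ such that $u=g-\bar g$ satisfies

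$$
\|u(s_n)\|_X\le\varepsilon_n,\qquad\sup_{[s_n,s_{n+1}]}\|u\|_X\to0. \tag{7.1}
$$

Then $s_n$ increases to some $T_1<T_*$, and $m(t)\to\bar m(T_1)$ in $W^{1,6}$ as $t\uparrow T_1$. We set $j=0$ and $m=\bar m$ on $[T_1,T]$. If the costs are summable, then $m$ is a solution on all of $[0,T]$, and $m(T)=\bar m(T)$.

It remains to construct the $n$th step. We write $t=s_n$ and drop the index $n$ from $\varepsilon,\theta,\tau$.

### 7.1. Proof of Theorem 1.2

Take $N=n^{7/8}$ and $\tau=\varepsilon^{16}$. The matrix $v=-u(t)\bar g(t)^{-1}$ satisfies $\|v\|_X\le C\varepsilon$. For large $n$ we have $C\varepsilon\le e^{-C_1N}$, so Proposition 4.1 applies. It gives a control supported in $(t,t+\tau)$ with cost at most $C\varepsilon^{1/20}$.

By (5.1), with $a=C\varepsilon^{1/20}$,

$$
u(t+\tau)=(S(\tau)-1)u(t)+(G(t+\tau)-1-v)\bar g(t)+O_X(\varepsilon^{21/20}).
$$

Proposition 4.1 and (2.1) yield

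$$
\|u(t+\tau)\|_X\le C\varepsilon,\qquad\|u(t+\tau)\|_{L^6}\le C\varepsilon/N .
$$

Hence (5.2) gives

$$
\|u(s_{n+1})\|_X\le C\big(n^{-1/8}+n^{-3/8}\big)\varepsilon\le\varepsilon/2,
$$

provided $n_0$ is large. Throughout the step, $\|u\|_X\le C\varepsilon^{1/20}$. This proves (7.1).

The costs sum to at most $C\sum2^{-n/20}$. The current is therefore integrable with values in every $C^\ell$, and it is smooth except at $T_1$. ∎

### 7.2. Proof of Theorem 1.3

Fix for the moment an integer $L\ge8$, and take

$$
N_1=n^{4/5},\qquad N=n^{9/10},\qquad\tau=\varepsilon^{1/L}.
$$

We will use that $e^{CN}\varepsilon^\delta\to0$ as $n\to\infty$, for any fixed $C,\delta>0$. In Steps 1–3, $\bar g$ and $\bar m$ are evaluated at time $t$.

*Step 1: Changing the lift.* Put $v=u(t)\bar g^{-1}$. By (2.4) there is a unique real field $b\perp\bar m$ with

$$
\big(v+ic^2\sigma(b)\big)^\#(\bar m)=0,
$$

and it satisfies $\|b\|_{W^{1,6}}\le C\varepsilon$. Let $V=\sum_{r=1}^Jh_{f_r}\times h_{\tilde f_r}$ be given by Lemma 4.2 with $p=\bar m$. Write $V^\perp=V-V^\top$, which is parallel to $\bar m$. The matrix

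$$
\kappa=\bar g^{-1}\big(v+ic^2\sigma(b+V^\perp)\big)\bar g
$$

preserves the line $m_*$, and $\|\kappa\|_X\le N^C\varepsilon$.

We restart (2.5) from $g(t)(1-\kappa)$ in place of $g(t)$. This leaves $m(t)$ unchanged and requires no control. In (7.1), the value $u(s_n)$ is understood before this change. After the change,

$$
u(t)=-ic^2\sigma(b+V^\perp)\bar g+O_X(N^C\varepsilon^2). \tag{7.2}
$$

*Step 2: The control.* Let $\varphi$ be the $L$th derivative of a nonzero real function in $C_c^\infty(0,1)$, and put $\psi=\varphi'/\|\varphi'\|_{L^2}^2$. Then $\int\varphi'\psi=1$, and the moments of $\varphi'$ and $\psi'$ of order less than $L$ vanish.

Divide $(t,t+\tau)$ into $J$ equal intervals. Let $\varphi_r,\psi_r$ be the functions $\varphi,\psi$ transferred to the $r$th interval by an affine change of time. Define

$$
U=\sum_{r=1}^J\big(\varphi_r'\,c\sigma(h_{f_r})+\psi_r'\,c\sigma(h_{\tilde f_r})\big).
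$$

Lemma 5.3 applies with $a=C_Le^{CN}\sqrt\varepsilon$. Integration by parts and (2.3) give

$$
\int UZ\,ds=\sum_{r=1}^J[c\sigma(h_{f_r}),c\sigma(h_{\tilde f_r})]=ic^2\sigma(V).
$$

*Step 3: Contraction.* By (7.2), the function $y_0$ in Lemma 5.3 is

$$
y_0=ic^2\sigma(V^\top-b)\bar g-ic^2(S(\tau)-1)\big[\sigma(b)\bar g+\sigma(V^\perp)\bar g\big]+O_X(N^C\varepsilon^2).
$$

We have $\|\sigma(b)\bar g\|_X\le C\varepsilon$ and $\|\sigma(V^\perp)\bar g\|_{X_1}\le N^C\varepsilon$. For $n$ large depending on $L$, (2.1) and Lemma 4.2 give

$$
\|y_0\|_X\le C\varepsilon,\qquad\|y_0\|_{L^6}\le C\varepsilon/N_1 .
$$

Lemma 5.3 now yields

$$
\frac{\|u(s_{n+1})\|_X}{\varepsilon}\le C\big(n^{-1/20}+n^{-3/8}\big)+C_Le^{CN}\big(\varepsilon^{1/(16L)}+\theta^{-L}\sqrt\varepsilon\big).
$$

The right side is at most $1/2$ for large $n$. Throughout the step, $\|u\|_X\le Ca\le\varepsilon^{1/4}$.

*Step 4: Smoothness at the final time.* In this step the $\mathcal F$-valued control is $f=\sum_r(\varphi_r'f_r+\psi_r'\tilde f_r)$. If $\ell+1\le L/8$ and $n$ is large, then

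$$
\|\partial_t^\ell f\|_{\mathcal F}\le C_Le^{CN}\sqrt\varepsilon\,\tau^{-\ell-1}\le\varepsilon^{1/4}. \tag{7.3}
$$

Thus for each $L$ there is $n(L)$ such that, whenever $n\ge n(L)$, we have $\tau\le\theta$, the conclusions of Step 3, and (7.3). The number $n(L)$ does not depend on $t\in I$ or on the previous steps.

Take $n_0\ge n(8)$. At the $n$th step use a value $L=L_n\ge8$, where $L_n\to\infty$ so slowly that $n\ge n(L_n)$. Then (7.1) holds. By (7.3), every time derivative of $f$ tends to zero as $t\uparrow T_1$. The extension of $f$ by zero is therefore smooth, and $j=j_f\in C_c^\infty((0,T)\times W)$. ∎

## References

[AB] F. Alouges, K. Beauchard, Magnetization switching on small ferromagnetic ellipsoidal samples, *ESAIM Control Optim. Calc. Var.* 15 (2009).

[ABS] A. Agrachev, Yu. Baryshnikov, A. Sarychev, Ensemble controllability by Lie algebraic methods, *ESAIM Control Optim. Calc. Var.* 22 (2016).

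[ACLP] S. Agarwal, G. Carbou, S. Labbé, C. Prieur, Control of a network of magnetic ellipsoidal samples, *Math. Control Relat. Fields* 1 (2011).

[ARRV] G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, The stability for the Cauchy problem for elliptic equations, *Inverse Problems* 25 (2009).

[AS] A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).

[BCR] K. Beauchard, J.-M. Coron, P. Rouchon, Controllability issues for continuous-spectrum systems and ensemble controllability of Bloch equations, *Comm. Math. Phys.* 296 (2010).

[BP] K. Beauchard, E. Pozzoli, Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms, preprint (2024).

[Ca] A. P. Calderón, On an inverse boundary value problem, *Seminar on Numerical Analysis and its Applications to Continuum Physics*, Rio de Janeiro, 1980.

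[CC] J.-M. Coron, E. Crépeau, Exact boundary controllability of a nonlinear KdV equation with critical lengths, *J. Eur. Math. Soc.* 6 (2004).

[CF] G. Carbou, P. Fabrie, Regular solutions for Landau–Lifschitz equation in a bounded domain, *Differential Integral Equations* 14 (2001).

[CLT] G. Carbou, S. Labbé, E. Trélat, Control of travelling walls in a ferromagnetic nanowire, *Discrete Contin. Dyn. Syst. Ser. S* 1 (2008).

[CX] J.-M. Coron, S. Xiang, Global controllability to harmonic maps of the heat flow from a circle to a sphere, preprint (2024).

[DHP] R. Denk, M. Hieber, J. Prüss, R-boundedness, Fourier multipliers and problems of elliptic and parabolic type, *Mem. Amer. Math. Soc.* 166 (2003).

[He] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.

[Li] Y. Liu, Control of harmonic map heat flow with an external field, *J. Math. Anal. Appl.* (2020).

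[LK] J.-S. Li, N. Khaneja, Ensemble control of Bloch equations, *IEEE Trans. Automat. Control* 54 (2009).

[LN] M. Lakshmanan, K. Nakamura, Landau–Lifshitz equation of ferromagnetism: exact treatment of the Gilbert damping, *Phys. Rev. Lett.* 53 (1984).

[LR] G. Lebeau, L. Robbiano, Contrôle exact de l'équation de la chaleur, *Comm. Partial Differential Equations* 20 (1995).

[PT] Y. Privat, E. Trélat, Control and stabilization of steady-states in a finite-length ferromagnetic nanowire, *ESAIM Control Optim. Calc. Var.* 21 (2015).

[Ro] L. Robbiano, Fonction de coût et contrôle des solutions des équations hyperboliques, *Asymptotic Anal.* 10 (1995).

[RS1] A. Rüland, M. Salo, The fractional Calderón problem: low regularity and stability, *Nonlinear Anal.* 193 (2020).

[RS2] A. Rüland, M. Salo, Quantitative Runge approximation and inverse problems, *Int. Math. Res. Not.* (2019).

[Se] R. Seeley, Interpolation in $L^p$ with boundary conditions, *Studia Math.* 44 (1972).
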